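\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{result}{Result}
\renewcommand{\theresult}{\Alph{result}}

\newcommand{\eps}{\epsilon}
\newcommand{\U}{\mathbb{U}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\GG}{\mathcal{G}}

\begin{document}
\title{On $3/2$-stable maps and the conformally invariant CLE$_4$ metric}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the distances between the large faces of a $3/2$-stable Boltzmann map converge, jointly with the degrees of these faces, to the conformally invariant distances between the loops of a CLE$_4$ drawn on a critical quantum disk. This holds for the dual graph distance and for first-passage percolation.
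\end{abstract}

\section{Introduction}

This paper relates two random metric spaces: the set of faces of a large random planar map, and the set of loops of the Conformal Loop Ensemble CLE$_4$.

A $3/2$-stable map is a critical Boltzmann planar map in which a face of degree $2k$ has a weight of order $k^{-2}$, up to an exponential factor. Distances are measured on the dual map, so that the large faces act as hubs. The exponent $2$ separates a phase where balls grow polynomially from one where they grow exponentially \cite{BC,BCM}. At this value there is no Gromov--Hausdorff scaling limit \cite{K1}, and the natural question is whether the matrix of distances between the largest faces converges.

The candidate for the limit goes back to Werner and Wu \cite{WW}. They observed that an exploration of a CLE can be interrupted, and restarted from a uniformly chosen boundary point, without changing the law of the loops. By restarting more and more often, they obtained a conformally invariant growth process for $\kappa=4$, whose time is a distance from the loops to the boundary. Kammerer, Kavvadias, Miller and Tian \cite{KKMT} recently extended it to a metric on all loops (such a metric also appears in unpublished work of Sheffield, Watson and Wu). They showed that this metric is a function of the CLE$_4$, and that it is the limit as $\kappa\downarrow4$ of the graph distance between CLE$_\kappa$ loops.

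On the side of maps, Kammerer \cite{K2} obtained the scaling limit of the distances from the large faces \emph{to the root face}. He conjectured that the whole matrix converges to a metric on the loops of a CLE$_4$ on a critical quantum disk. In \cite{K3}, he obtained the limit of the tree of first-passage geodesics to the root, and proposed to build the limiting metric by adding shortcuts to this tree. The case of geodesics for the graph distance was left open. The introduction of the third part of \cite{KKMT} predicts that the limit is the conformally invariant metric, and announces future work identifying the two distances to the boundary. To our knowledge, even the existence of a limit for the matrix was not known.

Our main result settles this problem: \emph{For both the dual graph distance and the first-passage distance, the rescaled distances between the large faces of a $3/2$-stable map converge to the conformally invariant CLE$_4$ metric, while their degrees converge to the quantum lengths of the loops.} The scaling constants are explicit.

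The first point of the proof is to apply the restarting idea of \cite{WW} to maps and to CLE$_\kappa$ at the same time, with boundary length in place of harmonic measure. We explore layer by layer, and start each layer from a new uniform point. This does not affect the perimeters, but it inserts an independent uniform rotation between any two layers. The microscopic features of the layers then average out, so that all our models have the same limiting geodesics to the root. Following geodesics backwards and discarding the small jumps is the method of \cite{K3} for first-passage percolation. Restarting is what makes it work for graph distances.

The second point is to show, in one solvable model, that a geodesic between two large faces consists of boundedly many pieces of geodesics to the root. A change of root then transfers the resulting formula for the metric to all the other models. The use of such pieces and of re-rooting comes from the proofs of uniqueness of the Brownian map \cite{LG,Mi}. A related description of the CLE$_4$ metric is obtained in \cite{KKMT} by other means; we will not use it.

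\section{Background and main statement}

We collect here the definitions, and the results from the literature on which we rely.

\subsection{Stable maps and the CLE$_4$ metric}

Let $(q_k)_{k\ge1}$ be non-negative weights. The weight of a rooted bipartite planar map is the product of $q_{\deg(f)/2}$ over its non-root faces. Let $W^{(m)}$ be the total weight of the maps whose root face has degree $2m$. As in \cite{K2}, we suppose that the weights are critical of type $2$: for some $p,c>0$,
\[ W^{(m)}\sim \frac p2\, c^{m+1}m^{-2}. \]
Sample a map with root face $f_0$ of degree $2n$ proportionally to its weight, and let $f_1,f_2,\ldots$ be its other faces, ranked by decreasing degree. We write $d_{\rm gr}$ for the graph distance on the dual map, and $d_{\rm fpp}$ for the distance obtained by giving the dual edges independent exponential lengths of mean $1$.

For $\kappa\in[4,8)$, let $\LL^\kappa(z)$ be the loop that surrounds $z$ in a non-nested CLE$_\kappa$ in the unit disk $\U$. When $\kappa>4$, declaring two loops adjacent if they intersect defines graph distances between loops, and from loops to $\partial\U$.

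\begin{result}[\cite{KKMT}, Parts I--III]\label{RA}
There is a conformally invariant metric $D$ on the loops of a CLE$_4$, determined by these loops, for which $D(\cdot,\partial\U)$ is the time of the uniform exploration of \cite{WW}. As $\kappa\downarrow4$, the loops $\LL^\kappa(z)$ for rational $z$ (in the Hausdorff topology), together with their graph distances to each other and to $\partial \U$ multiplied by $(\kappa-4)/2$, converge in law to the loops $\LL^4(z)$ and the corresponding $D$-distances.
\end{result}

The normalizing factor in \cite{KKMT} is the probability that $\LL^\kappa(0)$ touches $\partial\U$. By \cite{ASYZ}, it equals $1-\sin(\pi(\kappa/4+8/\kappa))/\sin(\pi(\kappa/4-1))$, which is equivalent to $(\kappa-4)/2$.

Now draw the CLE$_4$ on an independent critical ($\gamma=2$) quantum disk of boundary length $1$, see \cite{AHPS}. The quantum length $|\LL|$ of a loop is the boundary length of the surface that it encloses. Let $\LL_1,\LL_2,\ldots$ be the loops ranked by decreasing length, and let $\LL_0=\partial\U$. The root face is a single vertex of the dual map, so we also treat $\partial\U$ as a single point: we put $\bar D(0,i)=\bar D(i,0)=D(\LL_i,\partial\U)$ and, for $i,j\ge1$,
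\[ \bar D(i,j)=\min\big(D(\LL_i,\LL_j),\ \bar D(0,i)+\bar D(0,j)\big). \]

\begin{theorem}\label{main}
As $n\to\infty$, each of the two arrays
\[
\Big(\frac{\deg f_i}{2n},\ \frac{2\,d_{\rm gr}(f_i,f_j)}{\log n}\Big)_{i,j\ge0}
\quad\text{and}\quad
\Big(\frac{\deg f_i}{2n},\ 2p\,d_{\rm fpp}(f_i,f_j)\Big)_{i,j\ge0}
\]
converges in law, for the product topology, to $(|\LL_i|,\bar D(i,j))_{i,j\ge0}$.
\end{theorem}

\subsection{Peeling maps and loop ensembles}

For $k\ge0$, put $\nu(k)=q_{k+1}c^k$ and $w(k)=\nu(-k-1)=2W^{(k)}c^{-k-1}$. Peeling reveals a map one edge at a time. The unexplored regions are called \emph{holes}.

\begin{result}[\cite{Bu,BCM,Cu}]\label{RB}
During a peeling exploration, the holes contain independent Boltzmann maps. When an edge of a hole with $2m$ edges is peeled, a face of degree $2k+2$ is found with probability $\nu(k)w(m+k)/w(m)$. With probability $w(j)w(m-1-j)/(2w(m))$, where $0\le j<m$, the edge is instead glued to the edge $2j+1$ steps ahead, which creates holes with $2j$ and $2(m-1-j)$ edges.

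Moreover, $\nu$ is a probability measure with $\nu(-k)\sim pk^{-2}$ and $\nu([k,\infty))\sim p/k$. The random walk with step law $\nu$, taken at time $\lfloor nt/p\rfloor$ and divided by $n$, converges to the symmetric Cauchy process with L\'evy measure $dy/y^2$.
\end{result}

There is an exact counterpart for $\kappa\in(4,8)$. Let $\theta=4/\kappa$ and $\gamma=4/\sqrt\kappa$. A \emph{generalized disk} of length $x$ is a tree of ordinary $\gamma$-quantum disks, which are independent given their boundary lengths. These lengths are $x^\theta s_1>x^\theta s_2>\cdots$, where the $s_k$ are the jumps of the normalized excursion of the spectrally positive stable process with Laplace exponent $\lambda^{1/\theta}$. The boundary is parametrized by a circle of length $x$ (this is the generalized length). We draw an independent non-nested CLE$_\kappa$ in each of the disks, and put
\[ \Pi(dy)=\big(1_{y<0}-\cos(\pi\theta)1_{y>0}\big)\,|y|^{-1-\theta}dy. \]

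\begin{result}[\cite{MSW}, Sections 3--5, with all loops of one color]\label{RC}
Move along the boundary from a uniform point, tracing each loop when it is first met; a full turn discovers the loops that touch the boundary. When the unexplored region splits, follow the part with the longer boundary. In a suitable time parametrization, its length is a pure-jump process, which jumps from $x$ to $x+y$ at rate
\[ \big(x/(x+y)\big)^{1+\theta}\,1_{y>-x/2}\,\Pi(dy). \]
A positive jump is a loop of length $y$, inserted behind the tip. A negative jump cuts off an arc of length $|y|$, ahead of or behind the tip with equal rates. Given the lengths, the unexplored region, the regions cut off and the insides of the loops are independent generalized disks with uniformly marked boundary points, and the first two carry independent CLE's. Iterating in the regions cut off discovers all the loops.
\end{result}

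We will treat three sequences of models together. In each of them there is a root face of length $\ell_0=x$, other faces of lengths $\ell_1\ge\ell_2\ge\cdots$, and distances $d^n(i,j)$. The law is denoted by $P^n_x$.
\begin{itemize}
\item[(U)] The Boltzmann map with root degree $2nx$, where each edge has length $1/(2n)$, and $d^n=2p\,d_{\rm fpp}$.
\item[(L)] The same map, with $d^n=d_{\rm gr}/b_n$ and $b_n=\frac12\log n$.
\item[(C)] The generalized disk of length $x$, for some sequence $\kappa_n\downarrow4$. The faces are the loops, the root face is the boundary, and $d^n$ is the graph distance divided by $b_n=1/(2-2\theta_n)\sim2/(\kappa_n-4)$.
\end{itemize}

\begin{result}[\cite{ACSW,GMQ}]\label{RD}
Draw an independent full-plane CLE$_\kappa$ on a sample of the (infinite) $\gamma$-quantum sphere measure. Choose a loop according to the counting measure, and one of its two sides. The length of the loop is distributed according to a multiple of $x^{-3-2\theta}dx$. Given this length, the chosen side with its outermost loops is a generalized disk with an independent CLE$_\kappa$.
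\end{result}

In case (C), let $\omega_n(dx)=x^{-3-2\theta_n}dx$. For maps, let $\omega_n$ give mass $n^4\nu(k-1)w(k)/(p^2k)$ to $k/n$. In all cases, $\omega_n$ converges vaguely to $x^{-5}dx$ on $(0,\infty)$. Furthermore, for any non-negative function $G$ of the configuration with two marked faces,
\begin{equation}\label{mtp}
\int\omega_n(dx)\,E^n_x\sum_{i\ge0}G(0,i)=\int\omega_n(dx)\,E^n_x\sum_{i\ge0}G(i,0).
\end{equation}
For maps, this is because the mass of $k/n$ is proportional to $q_kW^{(k)}/(2k)$, the weight of unrooted maps with a marked face of degree $2k$. In case (C), it follows from Result~\ref{RD}, because both sides count the pairs of loops that no third loop separates.

\subsection{From perimeters to a growth-fragmentation}

In all three cases, a step of the exploration either attaches a \emph{face} at the tip, or is a \emph{pinch}, which glues the tip to another boundary point and splits the hole in two. A pinch is forward or backward according to the position of the smaller hole. A \emph{cell} follows the larger hole at each pinch, and a child cell starts in the smaller one. Let $Y_t$ be the perimeter of a cell; in a map, each step lasts a time $p/n$. The \emph{size} of a step is the absolute value of the jump of $Y$.

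Let $S$ be the rescaled walk of Result~\ref{RB} or, in case (C), the sum of Poissonian jumps with intensity $\Pi$. We start it from $Y_0$, and give its negative jumps independent fair directions. On the paths where no jump halves the value or worse, the law of $Y$ up to time $t$ has density $w(nY_t)/w(nY_0)$, respectively $(Y_0/Y_t)^{1+\theta}$, with respect to that of $S$. (A tie between the two holes of a map can only lower the density.) For fixed $\delta$, the jumps of $S$ of size at most $\delta$ have mean $o(1)$ and variance $2\delta+o(1)$ per unit time. For maps this follows from Result~\ref{RB}, and in case (C) the mean is $-(1+\cos\pi\theta)\delta^{1-\theta}/(1-\theta)$. In particular, $S$ always converges to the Cauchy process.

Fix a large integer $K$. We stop each cell at the time $\sigma$ at which $Y$ leaves $(1/K,K)$, or at time $K$ if this comes first. Up to $\sigma$, the density is bounded and converges to $(Y_0/Y_\sigma)^2$. The \emph{$K$-skeleton} consists of the stopped first cell, of the stopped cells born at its pinches of size greater than $1/K$, and so on for $K$ generations. Its steps of size greater than $1/K$ are called \emph{marked}.

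It follows that when $x_n\to x$, the $K$-skeleton under $P^n_{x_n}$ converges in law (in the Skorokhod sense for each cell) to that of a limiting system of cells, which is the same in all cases. Its cells jump from $x$ to $x+y$ at rate $x^2y^{-2}(x+y)^{-2}1_{y>-x/2}\,dy$. This is one of the growth-fragmentations of \cite{BBCK}. We still call its positive jumps faces and its negative jumps pinches. The \emph{height} $H$ of a jump is the integral of $dt/Y_t$ along the line of cells that leads to it. The face lengths $\ell_1>\ell_2>\cdots$ are distinct. Changing $x$ multiplies all lengths by a constant and does not change the heights.

\begin{result}[\cite{K2}, see also \cite{BBCK,AHPS,AG}]\label{RE}
For $x=1$, the limiting sequence $(\ell_i)_{i\ge1}$ has the law of $(|\LL_i|)_{i\ge1}$, and it is the limit in law of $(\deg (f_i)/2n)_{i\ge1}$.
\end{result}

\begin{lemma}\label{exhaust}
Let $x_n\to x$ and $\eps>0$. The probability that some face longer than $\eps$ is not marked tends to $0$ as $n\to\infty$ and then $K\to\infty$. For maps, the same holds for the pinches of size greater than $\eps$. In case (C), $\limsup E^n_{x_n}\sum_{i\ge1}\ell_i^2\le x^2$.
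\end{lemma}

\begin{proof}
For maps, the number of marked faces longer than $\eps$ is at most the number of all such faces, and the two have the same limit in law by Result~\ref{RE}. This gives the first claim. Next, explore the skeleton, and then the rest of the map until a pinch of size greater than $\eps$ is found. For some $\eps'>0$ that does not depend on $K$, the holes created by this pinch contain a face longer than $\eps'$ with probability at least $1/2$. This face is not marked, so the second claim follows from the first.

In case (C), let $\Lambda(dy)=(1+y)^{-1-\theta}1_{y>-1/2}\Pi(dy)$ and
\[ A=\int_{y>0}y^2\Lambda(dy),\qquad A'=-\int\big((1+y)^2-1+y^21_{y<0}\big)\Lambda(dy). \]
In terms of the Beta function, $A=-\cos(\pi\theta){\rm B}(2-\theta,2\theta-1)$ and
\[ A'={\rm B}(1-\theta,1-\theta)+2\cos(\pi\theta){\rm B}(1-\theta,2\theta)-A . \]
Both tend to $1$ as $\theta\to1$. Add to $Y_t^2$ the squares of the negative jumps before $t$, and $A'/A$ times the squares of the positive ones. This is a non-negative local martingale, so that summing over generations gives $E\sum_{i\ge1}\ell_i^2\le x_n^2A/A'$.

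In the limiting system, $A=A'=1$ (the latter as a principal value). The mean sum of the squared perimeters at height $u$ is therefore $x^2e^{-u}$, see \cite{Be}, and hence $E\sum_{i\ge1}\ell_i^2=x^2$. By Fatou's lemma, the mean contribution of the unmarked faces tends to $0$.
\end{proof}

\section{The restarted explorations}

We now specify where to peel. The exploration of a hole is divided into \emph{rounds}, and \emph{each round starts from a new point, chosen uniformly on the boundary of the hole}.
\begin{itemize}
\item In case (U), a round is a single step. Each boundary edge is peeled at rate $1$, and the height of a step is $2p$ times the date at which it occurs.
\item In cases (L) and (C), the whole boundary is declared old when the round begins. The tip moves forward along the old boundary, and leaves behind it the new boundary provided by the faces that it finds. Each hole is thus bounded by a new arc followed by an old arc, with the tip between them. After a pinch, the round goes on in both holes, and it ends in a hole when no old boundary is left there. The steps of the $r$-th round have height $r/b_n$.
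\end{itemize}
Three observations will be used throughout.
\begin{enumerate}
\item Let $\GG$ be generated by the perimeters of all cells, the directions of the pinches and the heights. It describes each round up to a rotation. The law of the content of a hole, seen from the starting point of a round, does not depend on that point. Hence restarting does not change the law of the cells, and \emph{given $\GG$, the starting points are independent and uniform}. In case (C), all loops are still discovered, since the sum of the $\ell_i^2$ over the discovered loops keeps the same finite mean.

\item For two times $s\le t$ of a round, define a map $\pi_{s,t}$ from the boundary at time $t$ to the boundary at time $s$ as follows. A point that was already present at time $s$ is sent to itself, and a point of a face found in between is sent to the point where this face was attached. For a whole round, we call this the \emph{parent map}. In a map, a round starts at the edge containing the chosen point, and we represent each edge by its point whose distance to the chosen one is a multiple of $1/(2n)$. In this way the rotations are continuous variables.

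\item The \emph{foot} of a face is its attachment point. The two feet of a pinch are the images of the two glued points on the boundary at the beginning of the round. A face $a$ is an \emph{ancestor} of a step $e$ if, on iterating the parent maps from a foot of $e$, one lands on $a$ at the end of the round of $a$. The root is an ancestor of all steps. The successive faces met in this way are adjacent. (In case (C), this holds almost surely because feet are uniform, and because the faces of a round cover the new boundary up to a null set, the evolution being pure-jump.)
\end{enumerate}

The height of a face is its $d^n$-distance to the root. For (U), this is the usual consequence of the lack of memory of exponential variables \cite{BC}. For (L) and (C), the third observation provides a path, and no shorter one exists because a round finds all the faces adjacent to the boundary of its hole. The third observation also shows that
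\begin{equation}\label{updown}
d^n(a,b)\le H_b-H_a,\qquad\text{respectively}\qquad d^n(a,b)\le 2H_e-H_a-H_b+o(1),
\end{equation}
when $a$ is an ancestor of the face $b$, respectively when $a$ and $b$ are both ancestors of the pinch $e$. The goal of this section is the following statement.

\begin{proposition}\label{tree}
The limiting system can be equipped with a random ancestral relation, in such a way that the following holds in all three cases and for all weights. For each $K$ and $x_n\to x$, the $K$-skeleton, the heights of its marked steps and the ancestral relation between them converge jointly in law to those of the limiting system.
\end{proposition}

We first look at one cell up to time $\sigma$. The rounds cut its life into intervals $I_1,I_2,\ldots$ (the first and last ones may be incomplete rounds). For an interval $I$, let ${\rm osc}(I)$ be the oscillation of $Y$ on $I$, to which we add $1/n$ for maps. Constants may depend on $K$.

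\begin{lemma}\label{rounds}
\begin{itemize}
\item[(i)] The sum $\sum_k{\rm osc}(I_k)^2$ is tight. Its restriction to the intervals that contain no step of size greater than $\delta$ tends to $0$ in probability as $n\to\infty$ and then $\delta\to0$.
\item[(ii)] When both boundaries are rescaled to length $1$, the map $\pi_{s,t}$ is uniformly within $C\,{\rm osc}([s,t])$ of a rotation.
\item[(iii)] The largest duration of an $I_k$ tends to $0$ in probability. So does the supremum over $t\le\sigma$ of the difference between $\int_0^tds/Y_s$ and the height gained by time $t$.
\end{itemize}
\end{lemma}

\begin{proof}
The density being bounded, we can prove the probabilistic statements for $S$. Without its jumps larger than $\delta$, this process is the sum of a martingale with variance $(2\delta+o(1))t$ and of a drift of total variation $o(1)$. The endpoints of the $I_k$ are stopping times. By Doob's inequality on each $I_k$, the sum of the squared oscillations of this process has mean at most $C\delta+o(1)$. For maps, there are $O(n)$ intervals, so the added terms $1/n$ are negligible. Since the number and the sizes of the larger jumps are tight, (i) follows.

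In case (U), (ii) is clear. Also, given $Y$, the height increments are independent exponential variables with means $p/(nY)$, which gives (iii).

We turn to (L) and (C). Measure positions from the beginning of the new arc, and identify the boundary at time $s$ with $[0,Y_s]$. Write $o={\rm osc}([s,t])$. At a time $r\in[s,t]$ before the last step of the round, the boundary consists of a new arc of length $l_r$ followed by an old arc $[u_r,v_r]$, so that $Y_r=l_r+v_r-u_r$. The endpoint $v_r$ moves only when a backward pinch erases the whole new arc, and at such a time $Y_s-v_r\le Y_s-Y_r$. Hence, at all times,
\begin{equation}\label{luv}
0\le Y_s-v_r\le o\qquad\text{and}\qquad |l_r-u_r|\le2o.
\end{equation}
An old point $z$ has position $z+l_r-u_r$ at time $r$. A new point keeps its position as long as it survives. If it was created at time $r$, this position is in $[l_{r-},l_r]$ and its image is $u_{r-}$. The last step of the round shifts positions by at most $o$. As $Y\ge1/(3K)$, (ii) follows from (\ref{luv}).

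Let $\Sigma_t$ be the total size of the forward pinches before $t$. Those of size at most $1$ contribute a mean $(1+o(1))b_nt$ and a bounded variance, so that $\Sigma_t/b_n\to t$ uniformly, in probability. During a complete round $I_k=[T_k,T_{k+1}]$, the point $u$ starts from $0$. It advances by the sizes of the forward pinches and, in a map, by one edge at each other step. Just before the last step, $v-u\le{\rm osc}(I_k)$. With (\ref{luv}), this gives
\[ \big|\Sigma_{T_{k+1}}-\Sigma_{T_k}-Y_{T_k}\big|\le C\,{\rm osc}(I_k)+C(T_{k+1}-T_k). \]
By (i) and the Cauchy--Schwarz inequality, the sum of these errors over $N$ rounds is at most $1+\sqrt N$ times a tight variable. Since $Y_{T_k}\ge1/K$, the number of rounds divided by $b_n$ is therefore tight, and
\[ \sup_{t\le\sigma}\Big|\,b_n^{-1}\sum_{T_k\le t}Y_{T_k}-t\,\Big|\longrightarrow0 \]
in probability. The first part of (iii) follows. For the second, integrate $1/Y$ against $b_n^{-1}\sum_kY_{T_k}\delta_{T_k}$. By Skorokhod tightness, $1/Y$ is uniformly close to a step function with a tight number of steps, which concludes the proof.
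\end{proof}

The parent map of a single large step is explicit. For $s\in(0,1)$ and $z\in[0,1)$, let
\[ A_s(z)=\frac{(z-s)_+}{1-s},\qquad B_s(z)=(1-s)z,\qquad B'_s(z)=1-s+sz, \]
and extend these functions by $g(z+1)=g(z)+1$. The first corresponds to a face that occupies the part $[0,s]$ of the new boundary. The other two correspond to the larger and to the smaller hole of a pinch with feet $0$ and $1-s$. These maps are not all continuous, so we control them with a function of Yamada--Watanabe type (compare \cite{LP,K3}). For $\eta>0$, let
\[ \varphi(z)=|z|+\frac{(\eta-|z|)_+^2}{2\eta}. \]
Note that $|\varphi'|\le1$ and that $\varphi'$ is $(1/\eta)$-Lipschitz.

\begin{lemma}\label{yw}
Let $V$ be uniform on $[0,1]$, and let $g$ be one of the three maps above. Then
\[ E\,\varphi\big(g(z-V)-g(z'-V)\big)\le\varphi(z-z')+\eta/2 \]
for all $z,z'$. For $A_s$ and $B_s$, one can replace $\eta/2$ by $4\min(s^2,\eta s)$.
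\end{lemma}

\begin{proof}
Suppose that $r=z-z'>0$, and let $R=g(z-V)-g(z'-V)$. Then $R\ge0$ because $g$ is non-decreasing, and $ER=r$ because $g-{\rm id}$ is periodic. This gives the first bound.

For $A_s$ and $B_s$, we have $-s\le g-{\rm id}\le0$ and $\int_0^1(1-g')_+=s$. Hence $|R-r|\le s$ and $E|R-r|=2E(r-R)_+\le2rs$. If $r\le2\eta$, then
\[ E\varphi(R)-\varphi(r)\le E|R-r|\,\min(1,s/\eta)\le4\min(s^2,\eta s). \]
If $r>2\eta$, the left-hand side is at most $(\eta/2)P(R<\eta)$. This probability is at most $2s$ by Markov's inequality, and it vanishes unless $s>\eta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tree}]
The heights converge by Lemma~\ref{rounds}. Fix $\delta<1/K$, and call a round \emph{large} if it contains a step of size greater than $\delta$. By Lemma~\ref{rounds}(iii) and the convergence of the skeleton, with probability tending to $1$, each large round contains only one such step, and the oscillations before and after this step are $o(1)$. This includes the part of the round that takes place in a child cell.

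We condition on $\GG$, and identify the boundary at the beginning of each round with $\R/\Z$, by induction from the root. For this, we choose in each round a reference point on the initial boundary and one on the final boundary (on each of the two, after a marked pinch). Let $f$ be a lift of the parent map, with these points as origins.
\begin{itemize}
\item If the round is not large, Lemma~\ref{rounds}(ii) allows us to choose them so that $|f-{\rm id}|\le C\,{\rm osc}$. By shifting the final one, we can also ensure that $\int_0^1(f-{\rm id})=0$.
\item If it is large, the parent map is $g=A_s$, $B_s$ or $B_s'$, composed on both sides with maps that are within $o(1)$ of rotations. We choose the points so that $\int_0^1|f-g|=o(1)$, and so that the feet of the large step are within $o(1)$ of $0$ and, for a pinch, of $1-s$.
\end{itemize}
Let $V$ be the coordinate of the initial reference point, and give the same coordinate to the final one. The parent map then reads
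\[ z\mapsto V+f(z-V). \]
The maps $f$ are $\GG$-measurable. Each $V$ is the coordinate of the starting point of the round plus a $\GG$-measurable shift, so that the $V$'s are independent and uniform given $\GG$.

Define a simplified ancestral relation with the same $V$'s as follows. Replace $f$ by the identity in the rounds that are not large, and by $g$ in the large ones. Put the feet exactly at $V$ and $V+1-s$, and let a large face occupy exactly $V+[0,s]$.

Follow a foot of a marked step backwards in both systems, and let $Z$ be the difference between the two positions. Initially $Z=o(1)$. In a round that is not large, $Z$ receives a conditionally centered increment bounded by $C\,{\rm osc}$, so that $E\varphi(Z)$ increases by at most $C\,{\rm osc}^2/\eta$. In a large round, we use Lemma~\ref{yw} and $|\varphi'|\le 1$. A map $B'_s$ is used at most $K$ times. Hence, at any stage,
\[
E\big(|Z|\,\big|\,\GG\big)\le\frac{(K+1)\eta}2+4\sum_{\rm large}\min(s^2,\eta s)+\frac C\eta\sum_{\rm not\ large}{\rm osc}^2+o(1).
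\]
Let $n\to\infty$, then $\delta\to0$, and then $\eta\to0$. The second sum vanishes by Lemma~\ref{rounds}(i). The first vanishes by dominated convergence, because the jumps of the limiting skeleton are square summable.

A marked face $a$ occupies $V_a+[0,s]$ up to a set of measure $o(1)$, and $V_a$ is independent of the two positions at the end of its round. The conditional probability that exactly one of the two lands on $a$ is thus at most $2E(|Z|\mid\GG)+o(1)$. The number of marked steps being tight, the true and the simplified relations agree with a probability that tends to $1$ as $n\to\infty$ and then $\delta\to0$.

For fixed $\delta$, the simplified relation is a function of the finite tree of steps of size greater than $\delta$, of their parameters $s$, and of independent uniform variables. It is almost surely locally constant in the parameters. It therefore converges jointly with the skeleton, to a limit that does not depend on the model. Letting $\delta\to0$, we get the same conclusion for the true relation. The limits are consistent in $K$, and this defines the relation on the whole limiting system.
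\end{proof}

In the limiting system, join each step $e$ to each of its ancestors $a$ by an edge of length $H_e-H_a$. Let $d^*(i,j)$ be the infimum of the lengths of the finite paths from the $i$-th to the $j$-th face. Its law does not depend on $x$. Lemma~\ref{exhaust}, Proposition~\ref{tree} and (\ref{updown}) imply the following.

\begin{corollary}\label{upper}
If $x_n\to x$, then $d^n$ is tight under $P^n_{x_n}$. Any subsequential limit $d$, taken jointly with the face lengths and with the data of Proposition~\ref{tree}, satisfies $d\le d^*$ and $d(0,i)=H_i$.
\end{corollary}

\section{The uniform exploration of a solvable map}

In this section, we only consider case (U), for the weights of \cite[Section 6]{BC} given by
\[ \nu(k)=\frac{1_{k\neq0}}{4k^2-1},\qquad w(m)=\frac1{(2m+1)(2m+3)} . \]
Geodesics are almost surely unique, and the ancestors of a face are the faces on its geodesic to the root. Let $\chi\ge0$ be a non-zero continuous function with compact support in $(0,\infty)$.

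\begin{proposition}\label{solv}
In this model, if the length of the root is sampled proportionally to $\chi(x)\omega_n(dx)$, then $d=d^*$ for every subsequential limit as in Corollary~\ref{upper}.
\end{proposition}

The proof consists in showing that along a geodesic between two large faces, the height has its local minima at large faces and its local maxima at large pinches. In the proofs of the next two lemmas, we count lengths in edges, and we use the time for which each edge is peeled at rate $1$.

Call a face a \emph{star} if there are three faces longer than $1/K$, within $d^n$-distance $K$ of it, whose geodesics to it end with three different edges.

\begin{lemma}\label{star}
For $x\le1$, the $P^n_x$-probability that the root is a star and that no face is longer than $K$ is at most $C(K)x^{9/2}$.
\end{lemma}

\begin{proof}
Let $N=\lfloor n/K\rfloor$. We can suppose that the root has $2k_0<N$ edges, where $k_0=nx$. Color three disjoint arcs of the root, and let new edges inherit the color of the peeled edge. A face then has the color of the edge through which its geodesic reaches the root. In a hole $h$ with $2m_h$ edges, the edges of color $s$ form an arc; let $a_{s,h}$ be their number. The color $s$ is \emph{active} until the first time at which some $a_{s,h}$ is at least $N$. This happens at the latest when a face longer than $1/K$ receives this color.

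Let $g(m)=w(m+N)/w(m)$. This function is increasing, at most $1$, and comparable to $((m+1)/(m+N))^2$. Define
\[ \Phi=\sum_{\tau}\ \prod_{h\in{\rm range}(\tau)}g(m_h)\prod_{s\ {\rm active}}\big(a_{s,\tau(s)}/N\big)^{5/6}, \]
where $\tau$ ranges over the maps from the active colors to the holes. We set $\Phi=0$ once a face longer than $K$ has been found. Let us show that, leaving aside the deactivation of colors, the drift of $\Phi$ is at most $C\Phi$.

It is enough to consider a single factor $T=g(m)\prod_{s\in J}(a_s/N)^{5/6}$, where $J$ is the non-empty set of colors assigned to a given hole and $1\le a_s<N$. After a step in this hole, $T$ is replaced by a sum over the assignments of $J$ to the new holes. We split this sum into two parts.

\smallskip
\emph{All colors of $J$ go to the larger (or only) new hole.} Let $2m'$ be its number of edges and $M=m+N$. The probability of an outcome multiplied by $g(m')/g(m)$ is
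\[ \nu(k)\frac{w(M+k)}{w(M)}\le\nu(k)\qquad\text{or}\qquad\frac{\nu(k)}2\,\frac{w(M-k)}{w(M)}\ge\frac{\nu(k)}2, \]
for a face with $m'=m+k$, or for a pinch on a given side with $m'=m-k$. These weights are the probabilities of distinct outcomes in a hole with $2M$ edges, so that they add up to at most $1$. Without the faces longer than $K$, they add up to at most $1-c_1/N$ for some $c_1>0$. As there are $2m$ edges, this deficit contributes at most $-2c_1(m/N)T$ to the drift.

It remains to add, with these weights, the relative changes of $\prod a_s^{5/6}$. Only the color of the peeled edge can gain edges. For a color with $a$ edges, the faces contribute at most
\[ a\sum_{k\ge1}\nu(k)\big((1+2k/a)^{5/6}-1\big)\le\frac56\sum_{k\le a}2k\nu(k)+C. \]
For each $k\le a/4$, there are $2(a-2k+1)$ choices of an edge and of a side for which the pinch removes $2k$ edges, all of this color. By concavity, they contribute at most
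\[ -\frac56\sum_{k\le a/4}(1-2k/a)\,2k\nu(k)\le-\frac56\sum_{k\le a}2k\nu(k)+C. \]
All other changes are non-positive. This first part, together with the loss of the old value of $T$, thus contributes at most $(C-2c_1m/N)T$.

\smallskip
\emph{Some color $s\in J$ goes to the smaller hole.} Let $2j\le m$ be its number of edges. For a given edge and side, this pinch has probability at most $Cj^{-2}$. The smaller hole meets the color $s$ for at most $4\min(m,N+j)$ choices of the edge and side, and the new factor is at most $Tg(j)/g(m)$. The contribution is therefore at most
\[ CT\sum_{1\le j\le m}\frac{\min(m,N+j)}{(N+j)^2}\Big(\frac{m+N}{m}\Big)^2\le C\big(1+\log(1+m/N)\big)T. \]

\smallskip
The sum of the two parts is at most $CT$, as claimed. When a color $s$ is deactivated in a hole $h$, we have $a_{s,h}\ge N$ and $g(m_h)$ is bounded below. Removing $s$ then multiplies $\Phi$ by at most a constant, as one sees from the terms with $\tau(s)=h$. Once all three colors are inactive, $\Phi=1$, unless it has been set to $0$. By optional stopping, the probability of reaching this state before height $K$ is at most
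\begin{equation}\label{three}
C\Phi_0\le C(k_0/N)^2\big(a_1a_2a_3/N^3\big)^{5/6},
\end{equation}
where $a_1,a_2,a_3$ are the sizes of the initial arcs.

Finally, number the edges of the root and consider dyadic intervals. Given three different edges, two of them lie in the two halves of a dyadic interval $I$, and the third lies in the sibling of $I$ or of one of its ancestors. These three arcs have sizes at most $2^r,2^r,2^{r'}$, with $r<r'$ and $2^{r'}\le4k_0$. For given $r$ and $r'$, there are at most $Ck_02^{-r}$ such triples. Since
\[ \sum_{r,r'}k_02^{-r}\,2^{5r/3}\,2^{5r'/6}\le Ck_0^{5/2}, \]
summing (\ref{three}) gives the bound $C(k_0/N)^{9/2}$.
\end{proof}

If neither of two faces is an ancestor of the other, their \emph{meeting} is the lowest pinch (if any) of which both are ancestors.

\begin{lemma}\label{gap}
Fix $\delta$ and $K$, and let $x_n\to x$. The probability that two faces longer than $\delta$ have a meeting of height at most $K$ and of size at most $\eps$ tends to $0$ as $n\to\infty$ and then $\eps\to0$.
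\end{lemma}

\begin{proof}
The number of faces longer than $\delta$ is tight, so we can fix the ranks of the two faces in the order of discovery. Give two colors to the edges that descend from them. After the second face is found, and until the meeting, at most one hole contains both colors. Its boundary consists of the two colored arcs and of two gaps, with $G_1$ and $G_2$ edges. Let $f(G)=(G+1)^{-1/2}$ and $\Psi=f(G_1)+f(G_2)$. We set $\Psi=0$ after the meeting, or when no hole contains both colors. We claim that the drift of $\Psi$ is at most $C\Psi$.

Let $G=G_1$, and let the hole have $2m$ edges. For $k\le G/4$, faces attached to the gap and pinches inside the gap change $G$ into $G+2k$ and $G-2k$, at respective rates
\[ G\nu(k)\frac{w(m+k)}{w(m)}\qquad\text{and}\qquad(G-2k+1)\nu(k)\frac{w(m-k)}{w(m)} . \]
Both are $G\nu(k)(1+O(k/G))$. The first-order terms cancel, and these steps contribute $O(f(G))$ to the drift of $f(G)$. Larger faces decrease $f(G)$.

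Two edges that separate $2j$ edges from $2j'$ edges are glued at rate $w(j)w(j')/w(m)$, which is at most $C(j+1)^{-2}+C(j'+1)^{-2}$. Consider the remaining steps that lead to a given $G'<G$ and do not set $\Psi$ to $0$. The hole that keeps both colors has at least $G'+G_2$ edges, and the other one has at least $G-G'-1$ edges. There are two possibilities. Either both glued edges are in the gap; there are then $G'+1$ pairs, and $G-G'>G/2$. Or one of two specific edges of the gap is glued to a colored edge, and we sum the rates over $j$. In both cases, the total rate is at most
\[ \frac C{G-G'}+\frac C{G'+G_2+1} . \]
The claim follows, because
\[ \sum_{G'<G}\frac{f(G')-f(G)}{G-G'}\le Cf(G)\qquad\text{and}\qquad\sum_{G'\ge0}\frac{f(G')}{G'+G_2+1}\le Cf(G_2). \]

The second face is attached to a uniform edge of its hole, whose perimeter is bounded below in probability by Lemma~\ref{exhaust}. Outside an event of vanishing probability, either this hole does not contain the first color, or both gaps initially have at least $\sqrt\eps\,n$ edges. At the meeting, each of the two new holes contains one of the gaps. If the meeting has size at most $\eps$, one gap therefore had at most $2\eps n$ edges just before. By optional stopping, this happens before height $K$ with probability at most $C(K)\eps^{1/4}+o(1)$.
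\end{proof}

\begin{proof}[Proof of Proposition \ref{solv}]
Fix $i$ and $j$. By choosing $K$ large, we can make the following event as likely as we wish: no face is longer than $K$, at most $K$ faces are longer than $1/K$, the faces $f_0,f_i,f_j$ are among them, and $H_i+H_j\le K$. Use (\ref{mtp}) to exchange the root with a star. By Lemma~\ref{star}, the probability that this event holds and that some star has length at most $\delta$ is bounded by
\[ C\int_0^\delta x^{9/2}\,\omega_n(dx)\le Cn^{-1/2}\sum_{k\le\delta n}k^{-1/2}\le C\sqrt\delta . \]

View the dual map as a metric graph, and follow the distance to the root along the geodesic from $f_i$ to $f_j$. This function has slopes $\pm1$. Its interior local minima are faces. Each of them is the root or a star, because the geodesics to $f_i$ and $f_j$ leave it upwards while the geodesic to the root leaves it downwards. The interior local maxima are inside edges, since a face has only one geodesic to the root, and they are the points where pinches occur.

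Cut the geodesic at its local minima, and consider a piece with endpoints $a$ and $b$. If it is monotone, one endpoint is an ancestor of the other, and its length is $|H_a-H_b|$. Otherwise, it goes up to a pinch $e$ of which $a$ and $b$ are ancestors, and its length is $2H_e-H_a-H_b$. In this second case, minimality shows that neither endpoint is an ancestor of the other, and that $e$ is their meeting.

By the bound above and Lemma~\ref{gap}, with probability as close to $1$ as we wish, all these faces are longer than some $\delta$ and all these pinches have size greater than some $\eps$. By Lemma~\ref{exhaust}, they are then marked in the $K'$-skeleton for some large $K'$. On this event, $d^n(i,j)$ is at least the distance in the finite ancestral graph formed by the root and the marked steps. By Proposition~\ref{tree}, this last distance converges to a quantity that is at least $d^*(i,j)$.
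\end{proof}

\section{The limiting metric}

\subsection{Changing the root}

We return to the three cases, with arbitrary weights.

\begin{proposition}\label{univ}
Under $P^n_1$, the array $(\ell_i,d^n(i,j))_{i,j\ge0}$ converges in law to $(\ell_i,d^*(i,j))_{i,j\ge0}$.
\end{proposition}

\begin{proof}
For $\chi$ as in the previous section, consider the bounded continuous functional
\[ F_\chi(d)=\frac{\chi(\ell_0)\sum_{i,j\ge0}\chi(\ell_i)\chi(\ell_j)\arctan d(i,j)}{\big(1+\sum_{i\ge0}\chi(\ell_i)\big)^2} . \]
Let $J_n(x)=E^n_xF_\chi(d^n)$, and let $J(x)$ be the mean of $F_\chi(d^*)$ in the limiting system started from $x$. The function $J$ is continuous by scaling.

By (\ref{mtp}), the integral $\int J_n\,d\omega_n$ does not change if $d^n(i,j)$ is replaced by $d^n(0,j)=H_j$. It therefore has a limit, which is the same for all models. Proposition~\ref{solv} identifies this limit as $\int J(x)x^{-5}dx$. On the other hand, Corollary~\ref{upper} shows that $\sup_x(J_n(x)-J(x))_+\to0$. It follows that $\int|J_n-J|\,d\omega_n\to0$ in every model.

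Take functions $\chi_k$ that are positive on $[1/k,k]$. Each neighborhood of $1$ has an $\omega_n$-mass that is bounded below. A diagonal argument thus provides $x_n\to1$ such that $J_n(x_n)\to J(1)$ for every $\chi_k$. Any subsequential limit $d$ under $P^n_{x_n}$ then satisfies $d\le d^*$ and $EF_{\chi_k}(d)=EF_{\chi_k}(d^*)$ for all $k$, so that $d=d^*$.

It remains to replace $x_n$ by $1$. In case (C), this is scale invariance. For maps, choose integers $r_n\to\infty$ with $n|x_n-1|\ll r_n\ll n$. Under both $P^n_1$ and $P^n_{x_n}$, the first $r_n$ steps of the first cell are within $o(1)$ in total variation of those of the random walk, because the density tends to $1$ in probability. This walk is aperiodic. By the local limit theorem, the two laws of the perimeter after $r_n$ steps are therefore within $o(1)$ of each other in total variation. We can thus couple the two maps so that, with probability tending to $1$, the two holes have the same perimeter and the same content (including, in case (U), the remaining edge lengths).

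By Lemma~\ref{exhaust}, the faces $f_1,\ldots,f_k$ lie in this hole with probability tending to $1$. By Lemma~\ref{rounds}(iii), the height $h$ reached after $r_n$ steps tends to $0$. In either map, the distances between $f_0,\ldots,f_k$ are within $2h$ of the distances obtained by collapsing everything outside the hole to a single vertex. The two limits are thus the same.
\end{proof}

\subsection{From CLE$_\kappa$ to CLE$_4$}

We now identify $d^*$ by looking at case (C). Two more known facts are needed. We embed an ordinary quantum disk in $\U$ by sending a point sampled from its area measure to $0$, with a uniform rotation. Lengths and areas are normalized as in \cite{AHPS}.

\begin{result}\label{RF}
As $\kappa\downarrow4$, the largest jump $s_1$ of the normalized stable excursion tends to $1$ in probability \cite{CK}. The field and the area measure of the $\gamma$-quantum disk of boundary length $1$ converge jointly in law (as a distribution, and weakly as a finite measure) to those of the critical disk \cite[Section 4]{AHPS}.
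\end{result}

\begin{proposition}\label{ident}
In case (C), under $P^n_1$, the array $(\ell_i,d^n(i,j))_{i,j\ge0}$ converges in law to $(|\LL_i|,\bar D(i,j))_{i,j\ge0}$.
\end{proposition}

The treatment of the lengths below follows the approach of \cite{AHPS,AG}.

\begin{proof}
We first check that the long loops lie in the largest disk. Let $\alpha=1/\theta$, and let $X$ be a stable variable with $Ee^{-\lambda X}=e^{\lambda^\alpha}$ and density $\rho$. The jumps $s_k$ are distributed like those of the stable bridge \cite{Ch}. Since $\rho(0)=1/|\Gamma(-1/\alpha)|$,
\[ E\sum_ks_k^{2\alpha}=\int_0^\infty s^{2\alpha}\,\frac{\rho(-s)}{\rho(0)}\,\frac{s^{-1-\alpha}}{\Gamma(-\alpha)}\,ds=\frac{|\Gamma(-1/\alpha)|}{\Gamma(-\alpha)}\,E\big(|X|^{\alpha-1}1_{X<0}\big). \]
This tends to $1$ as $\alpha\downarrow 1$, because $X\to-1$ in probability and $Ee^{-X}=e$. By Result~\ref{RF}, $E\sum_{k\ge2}s_k^{2\alpha}\to0$. By scaling, the conditional mean of the sum of the $\ell_i^2$ over the loops in the $k$-th disk is $C_ns_k^{2\alpha}$, and $C_n$ is bounded by Lemma~\ref{exhaust}. Hence, for each $i\ge 1$, the $i$-th longest loop lies in the largest disk with probability tending to $1$.

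Embed this disk in $\U$, independently of its CLE. By Results~\ref{RA} and~\ref{RF}, its field $h_n$, its area measure $\mu_n$, its loops and their distances converge to a critical disk $(h,\mu)$ with an independent CLE$_4$ and its metric $D$. Along a subsequence, we can suppose that this convergence is almost sure, and joint with that of the $\ell_i$.

For rational $z$, let $O_n(z)$ be the component of the complement of $\LL^{\kappa_n}(z)$ that contains $z$. It converges in the Carath\'eodory sense to the inside $O(z)$ of $\LL^4(z)$. For large $n$, the sets $O_n(z)$ and $O_n(z')$ are equal if $O(z)=O(z')$, and lie in different loops otherwise. By independence, the sets $O(z)$ carry all the mass of $\mu$. It follows that the restriction of $\mu_n$ to $O_n(z)$ converges to the restriction of $\mu$ to $O(z)$, and that finitely many sets $O_n(z)$ carry all of $\mu_n$ up to an arbitrarily small error.

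By Result~\ref{RC}, the inside of the $i$-th longest loop is a generalized disk of length $\ell_i$. Its largest component is thus an ordinary quantum disk given its boundary length $l_n$, and $l_n-\ell_i\to0$ in probability. The area of this component is bounded below in probability. With high probability, it is therefore one of finitely many sets $O_n(z)$. Passing to a further subsequence, we can suppose that it is $O_n(z_i)$, for a random rational point $z_i$.

Let $\psi_n$ map $\U$ conformally onto $O_n(z_i)$, with $\psi_n(0)$ sampled from $\mu_n$ and with a uniform rotation. By the above, we can suppose that $\psi_n$ converges locally uniformly to a conformal map $\psi$ onto $O(z_i)$. Then
\[ h_n\circ\psi_n+(2/\gamma+\gamma/2)\log|\psi_n'|\ \longrightarrow\ h\circ\psi+2\log|\psi'| . \]
By Result~\ref{RF} and scaling, the left-hand side and $l_n$ converge jointly in law to a critical disk and its boundary length. The limit of $\ell_i$ is therefore $|\LL^4(z_i)|$.

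The loops $\LL^4(z_i)$ are distinct and ranked by length, so that $|\LL^4(z_i)|\le|\LL_i|$. The two sides have the same law by Result~\ref{RE}, and hence $\LL^4(z_i)=\LL_i$. Finally, a shortest path between two loops of the largest disk either uses only loops of that disk or, up to a bounded error, goes through the root. As $b_n\sim2/(\kappa_n-4)$, Result~\ref{RA} gives $d^n(i,j)\to\bar D(i,j)$.
\end{proof}

Propositions~\ref{univ} and~\ref{ident} in case (C) show that $(\ell_i,d^*(i,j))_{i,j}$ has the same law as $(|\LL_i|,\bar D(i,j))_{i,j}$. Proposition~\ref{univ} in cases (L) and (U) is then Theorem~\ref{main}. \qed

\section{Comments and open questions}

\subsection{Some open questions}

Theorem~\ref{main} concerns one distance at a time, and it does not involve an embedding of the map. This leaves the following questions.
\begin{enumerate}
\item When $d_{\rm gr}$ and $d_{\rm fpp}$ are defined on the same map, do they converge jointly to the same sample of $\bar D$?
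\item Is there a discrete conformal embedding under which the large faces converge to the CLE$_4$ loops, jointly with their distances?
\item The only role of the logarithm in Lemma~\ref{rounds} is that $b_n\to\infty$. Does the theorem remain true when $W^{(m)}$ has an additional slowly varying factor?
\end{enumerate}

\subsection{The distance to the boundary}

Since $d^*(0,i)=H_i$, we also obtain a statement that involves no maps.

\begin{corollary}
On a critical quantum disk of boundary length $1$, the quantum lengths of the CLE$_4$ loops and the times $D(\LL_i,\partial\U)$ at which the uniform exploration discovers them are jointly distributed like the positive jumps of the limiting growth-fragmentation and their heights.
\end{corollary}

In the language of \cite{K2}, the distance of Werner and Wu and the Lamperti transform of the quantum distance thus have the same joint law with the loop lengths. We do not prove here that they are almost surely equal, which is the identification announced in \cite{KKMT}.

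The corollary also gives a check on the constants. By the proof of Lemma~\ref{exhaust}, the mean of the measure $\sum_{i\ge1}\ell_i^2\delta_{H_i}$ is $e^{-u}du$. Quantum area scales like the square of the length, so this agrees with the fact that $D(\LL^4(z),\partial\U)$ is exponential with mean $1$ for each $z$.

\end{document}
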